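\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\diag}{\mathrm{diag}}

\begin{document}
\title{The smallest diameter of a homogeneous space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use normal homogeneous Finsler metrics to find sharp lower bounds, independent of the dimension, for the diameters of homogeneous spaces. Freedman, Kitaev and Lurie proved that every nontrivial coset space of a compact connected centerless Lie group has diameter at least about $0.12$ in the operator norm. We show that the best constant is $\beta=\arccos\frac{3\sqrt5-1}{8}\approx0.776$, and we determine all coset spaces of diameter less than $\pi/4$. We then prove that a nonflat compact homogeneous Riemannian manifold with sectional curvature at most $1$ has diameter at least $\beta/2$, with equality only for the Poincar\'e homology sphere. The same bound holds for normal homogeneous Finsler spaces with flag curvature at most $1$.
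\end{abstract}

\section{Introduction}

Our aim is to determine how small a compact homogeneous space can be when its dimension is unrestricted. The question has an algebraic form and a Riemannian form.

The algebraic form comes from the work of Freedman, Kitaev and Lurie \cite{FKL}, which was motivated by the universality of quantum gates. Let $G$ be a compact connected Lie group with trivial center. For $g\in G$, let $|g|\in[0,\pi]$ be the largest rotation angle of $\Ad(g)$. Then $d(g,g')=|g^{-1}g'|$ is a bi-invariant distance. For a closed subgroup $H$, the diameter of $G/H$ is
\[
\delta(G,H)=\max_{g\in G}\min_{h\in H}d(g,h).
\]
It is proved in \cite{FKL} that $\delta(G,H)$ is at least a universal constant, approximately $0.12$, whenever $H\ne G$. To our knowledge, the best constant has not been determined.

The Riemannian form comes from Gromov's theorem on almost flat manifolds \cite{Gr,BK}. That theorem implies that a compact homogeneous $n$-manifold with $|\sec|\le1$ and diameter less than some $\varepsilon(n)$ is a torus. It needs bounds on the curvature from both sides, since $S^3$ has metrics with $\sec\le1$ and arbitrarily small diameter \cite{BG}. One may ask whether, for homogeneous metrics, an upper bound alone gives a gap independent of $n$, and which space is then the smallest.

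We connect the two questions by the construction of Xu and Deng \cite{XD}. Any bi-invariant Finsler metric on $G$ subduces a \emph{normal homogeneous} Finsler metric on $G/H$. Xu and Deng study these spaces through flat tori coming from Cartan subalgebras, which turns a geometric condition into a problem on root systems. Their condition is positive flag curvature. We follow the same plan with the condition of small diameter.

Let $I\subset\SO(3)$ be the icosahedral group, and put
\[
\beta=\arccos\frac{3\sqrt5-1}{8}=0.7762\ldots<\frac\pi4 .
\]

\begin{theorem}\label{main1}
Let $G$ be a compact connected Lie group with trivial center, and let $H$ be a proper closed subgroup. Then $\delta(G,H)\ge\beta$. Moreover, the following conditions are equivalent.
\begin{description}
\item{\rm (1)} $\delta(G,H)<\pi/4$.
\item{\rm (2)} $\delta(G,H)=\beta$.
\item{\rm (3)} Up to isomorphism, $G=\SO(3)^k\times G'$ and $H=I^k\times G'$, with $k\geq1$.
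\end{description}
\end{theorem}

The coset space $\SO(3)/I$ is the Poincar\'e homology sphere. With constant curvature $1$ it has diameter $\beta/2=0.3881\ldots$. Our second theorem shows that it also answers the Riemannian question, among all homogeneous metrics.

\begin{theorem}\label{main2}
Let $M$ be a compact connected homogeneous Riemannian manifold with $\sec\le1$. If $M$ is not flat, then $\mathrm{diam}\,M\ge\beta/2$. Equality holds if and only if $M$ is the Poincar\'e sphere of constant curvature $1$.

More precisely, if $\mathrm{diam}\,M<\pi/8$, then $M$ is a flat torus, or the Riemannian product of a flat torus (possibly a point) with a Poincar\'e sphere of constant curvature.
\end{theorem}

The bound also holds for the spaces of \cite{XD}, without any assumption of reversibility.

\begin{theorem}\label{main3}
Let $G$ be a compact connected Lie group, and let $(G/H,F)$ be a normal homogeneous Finsler space with flag curvature at most $1$. Then it is a torus with a translation invariant metric, or its diameter is at least $\beta/2$.
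\end{theorem}

Several ingredients have earlier sources. The averaging estimate for subgroups of positive dimension (Lemma \ref{average}) and the use of a shortest element in this problem go back to \cite{FKL}. Arguments with shortest elements are classical in the work of Bieberbach and Frobenius. Lemma \ref{blich} adapts an argument of Blichfeldt \cite{Bl}. The Chebyshev norm used in Section 6 is due to Berestovskii and Nikonorov \cite{BN}. The main new step is that a finite subgroup with small quotient determines a flat torus, which it meets in a dense and Weyl invariant lattice.

A related gap theorem for quotients of spheres, without an explicit constant, is proved in \cite{GLLM} with the help of the classification of finite simple groups. The only classification of finite groups that we use is that of the finite subgroups of $\SO(3)$.

Section 2 collects the preliminaries. In Section 3 we construct the flat torus and its lattice. In Section 4 we treat finite subgroups of simple groups by means of root systems. Theorem \ref{main1} is proved in Section 5, and Theorems \ref{main2} and \ref{main3} in Section 6.

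\section{Preliminaries}

Throughout, $G$ is a compact connected Lie group. Its Lie algebra $\g$ carries an $\Ad(G)$-invariant inner product, with norm $|\cdot|$ and angle $\angle$. When $G$ has trivial center, we identify the automorphisms of $G$ with those of $\g$.

\subsection{Normal homogeneous Finsler spaces}

An $\Ad(G)$-invariant Minkowski norm $\bar F$ on $\g$ subduces the norm
\[
F(y)=\min\{\bar F(X)\mid X(o)=y\}
\]
on the tangent space of $G/H$ at $o=eH$. Here $X\in\g$ is viewed as a vector field on $G/H$. The invariant metric $F$ is called normal homogeneous. The minimizing vector $X$ is the horizontal lift of $y$, and the geodesic with initial vector $y$ is $\exp(tX)\cdot o$. The projection $G\to G/H$ does not increase lengths, and it preserves the length of $\exp(tX)$; see \cite{PD,XD}. The formula for $F$ also makes sense for invariant norms which are not smooth.

We will use the following fact for the bi-invariant Riemannian distance $\rho$ on $G$:
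\begin{equation}\label{lip}
\rho(\exp X,\exp Y)\le|X-Y|.
\end{equation}
It holds because the differential of $\exp$ at $X$ is, after a left translation, the average $\int_0^1\Ad(\exp(-sX))\,ds$ of orthogonal maps. By projection, the Riemannian exponential map of a normal homogeneous Riemannian manifold does not increase distances either.

\subsection{The operator norm}

Let $\|X\|$ be the operator norm of $\ad X$. For $g\in G$ we have
\[
|g|=\max_{V\ne0}\angle(\Ad(g)V,V).
\]
Both quantities depend only on eigenvalues, and not on the inner product. The operator $\Ad(g)-1$ has norm $2\sin(|g|/2)$. If $c:[0,l]\to G$ is a curve starting at the identity, then
\begin{equation}\label{length}
|c(l)|\le\int_0^l\|c(t)^{-1}\dot c(t)\|\,dt ,
\end{equation}
because the integrand bounds the speed of $\Ad(c(t))V$ for every unit vector $V$.

\begin{lemma}\label{log}
Assume that $G$ has trivial center and $|g|<2\pi/3$. Then there is a unique $Y\in\g$ with $\exp Y=g$ and $\|Y\|<\pi$. It satisfies $\|Y\|=|g|$, and it is fixed by every automorphism which fixes $g$. In particular, if $g$ lies in a maximal torus, then $Y$ lies in the Lie algebra of that torus.
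\end{lemma}

\begin{proof}
Let $D$ be the principal logarithm of $\Ad(g)$. Its eigenvalues are $i\theta$ with $|\theta|\le|g|$. Suppose that the bracket of eigenvectors for $i\theta$ and $i\theta'$ is nonzero. Then this bracket is an eigenvector for some $i\theta''$ with $\theta''\equiv\theta+\theta'\pmod{2\pi}$. Since $|\theta+\theta'-\theta''|<2\pi$, we get $\theta''=\theta+\theta'$.

Thus $D$ is a derivation, so $D=\ad Y$ for a unique $Y$, and $\exp Y=g$. Conversely, if $\exp Y=g$ and $\|Y\|<\pi$, then $\ad Y$ is the principal logarithm. The remaining assertions follow from uniqueness.
\end{proof}

We write $Y=\log g$. By (\ref{length}) and Lemma \ref{log}, $\delta(G,H)$ is at most the diameter of the normal homogeneous Finsler metric subduced from $\|\cdot\|$, and the two agree when $\delta(G,H)<2\pi/3$. So Theorem \ref{main1} holds for both notions of diameter.

\subsection{Roots}

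Let $T$ be a maximal torus, with Lie algebra $\ft$ and Weyl group $W$. We regard a root $\alpha$ as a real linear form on $\ft$, such that $\ad V$ rotates the root plane of $\alpha$ with angular velocity $\alpha(V)$. Thus
\[
\|V\|=\max_\alpha|\alpha(V)|,\qquad V\in\ft .
\]
We identify roots with vectors of $\ft$, and put $\alpha^\vee=2\alpha/|\alpha|^2$. The reflection in $\alpha$ is $s_\alpha V=V-\alpha(V)\alpha^\vee$.

We say that an orthogonal map of $\g$ is \emph{small on $\ft$} if it turns every nonzero vector of $\ft$ through an angle less than $\pi/3$.

\begin{lemma}\label{roots}
Let $\g$ be semisimple. An isometric automorphism which preserves $\ft$ and is small on $\ft$ is the identity on $\ft$.
\end{lemma}

\begin{proof}
It permutes the roots. Two different roots of the same length make an angle of at least $\pi/3$. Hence it fixes every root.
\end{proof}

\subsection{The Poincar\'e sphere}

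The preimage $I^*\subset S^3$ of $I$ is the vertex set of the regular $600$-cell. The facets of this polytope are regular tetrahedra, whose edges subtend the angle $\pi/5$ at the origin \cite{Co}. The points of $S^3$ farthest from $I^*$ lie over the centers of the facets. Their distance $r$ from $I^*$ satisfies
\[
\cos^2r=\tfrac14\big(1+3\cos\tfrac\pi5\big),\qquad\mbox{so}\qquad\cos2r=\frac{3\sqrt5-1}{8}.
\]
Therefore $S^3/I^*$ has diameter $\beta/2$, and $\delta(\SO(3),I)=\beta$.

\section{Flat tori adapted to a finite subgroup}

In this section $G$ is nontrivial and has trivial center, $H$ is finite, and
\[
\delta=\delta(G,H)<\pi/3 .
\]
Since $G$ contains elements with $|g|=\pi$, the group $H$ is nontrivial.

\subsection{Shortest elements}

Choose $a\in H\setminus\{e\}$ such that $m=\rho(e,a)$ is minimal. Distinct elements of $H$ are then at $\rho$-distance at least $m$. A vector $X$ with $\exp X=a$ and $|X|=m$ will be called a \emph{short logarithm}.

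Let $L$ be the identity component of the centralizer of $a$. It is a proper subgroup of maximal rank. Its Lie algebra $\fl$ contains all short logarithms, and $\Ad(L)$ permutes them.

\begin{lemma}\label{shortest}
Keep the above notation.
\begin{description}
\item{\rm (1)} Let $\varphi$ be an isometric automorphism with $\varphi(H)=H$. If there are short logarithms $X$ and $X'$ with $\angle(\varphi X,X')<\pi/3$, then $\varphi(a)=a$.
\item{\rm (2)} If $h\in H$ and $d(h,L)<\pi/3$, then $h\in L$.
\end{description}
\end{lemma}

\begin{proof}
(1) By (\ref{lip}), $\rho(\varphi(a),a)\le|\varphi X-X'|<m$. Both elements belong to $H$, so they are equal.

(2) Write $h=bl$ with $l\in L$ and $|b|<\pi/3$. Let $X$ be a short logarithm, and put $X'=\Ad(l)X$. Then $\Ad(h)X=\Ad(b)X'$ makes an angle less than $\pi/3$ with $X'$. By (1), $h$ commutes with $a$, and hence so does $b$. By Lemma \ref{log}, $\log b\in\fl$. So $b$ and $h$ belong to $L$.
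\end{proof}

Let $\bar L=L/Z(L)$. This group has trivial center, and we identify its Lie algebra with $[\fl,\fl]$. Let $\bar H$ be the image of $H\cap L$ in $\bar L$. The projection $L\to\bar L$ does not increase rotation angles. Thus (2) of Lemma \ref{shortest} gives
\begin{equation}\label{descend}
\delta(\bar L,\bar H)\le\delta .
\end{equation}

\subsection{Adapted tori}

We call a maximal torus $T$ \emph{adapted} to $H$ if every isometric automorphism which preserves $H$ and is small on $\ft$ is the identity on $\ft$. A maximal torus is its own centralizer. So, for an adapted torus,
\begin{equation}\label{adapted}
h\in H\mbox{ and }\Ad(h)\mbox{ is small on }\ft\quad\Longrightarrow\quad h\in T .
\end{equation}

\begin{proposition}\label{torus}
There is an adapted maximal torus contained in $L$.
\end{proposition}

\begin{proof}
We use induction on $\dim G$, allowing all invariant inner products. By (\ref{descend}), $\bar L$ has a maximal torus $\bar T$ adapted to $\bar H$. If $\bar L$ is trivial, we take $\bar T$ trivial. The preimage $T$ of $\bar T$ in $L$ is a maximal torus of $G$, and $\ft=\mathfrak z(\fl)\oplus\bar\ft$. After conjugation in $L$, some short logarithm lies in $\ft$.

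Let $\varphi$ be an isometric automorphism which preserves $H$ and is small on $\ft$. By (1) of Lemma \ref{shortest}, it fixes $a$. Hence it preserves $L$, $H\cap L$ and $\mathfrak z(\fl)$. Its restriction to $[\fl,\fl]$ preserves $\bar H$ and is small on $\bar\ft$, so it is the identity on $\bar\ft$. Thus $\varphi$ preserves $\ft$, and Lemma \ref{roots} applies.
\end{proof}

We fix such a torus, and consider the lattice
\[
\Lambda=\{U\in\ft\mid\exp U\in H\}.
\]

\begin{proposition}\label{dense}
For every $V\in\ft$ there is $U\in\Lambda$ with $\|V-U\|\le\delta$. The lattice $\Lambda$ is generated by its vectors with $\|U\|\le2\delta$.
\end{proposition}

\begin{proof}
Choose $h\in H$ such that $b=h\exp(-V)$ satisfies $|b|\le\delta$. Then $\Ad(h)$ agrees with $\Ad(b)$ on $\ft$, so $h\in T$ by (\ref{adapted}). Hence $b\in T$, and we may take $U=V+\log b$.

Let $\Lambda'$ be the subgroup generated by the vectors of $\Lambda$ with $\|U\|\le 2\delta$. The closed $\delta$-neighborhoods of the cosets of $\Lambda'$ in $\Lambda$ are pairwise disjoint, and they form a locally finite cover of $\ft$. Since $\ft$ is connected, there is only one coset.
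\end{proof}

\subsection{The isotropy representation}

The next proposition will allow us to treat metrics which are not assumed to be normal.

\begin{proposition}\label{irred}
The simple ideals of $\g$ are irreducible, nontrivial and pairwise inequivalent as $H$-modules.
\end{proposition}

\begin{proof}
Let $\alpha\ne\gamma$, each being a root or zero. Choose $V\in\ft$ with $(\alpha-\gamma)(V)=\pi$, and $U\in\Lambda$ with $\|V-U\|\le\delta$. Then $|(\alpha-\gamma)(U)-\pi|\le2\delta<\pi$. So $e^{i\alpha}$ and $e^{i\gamma}$ are different characters of $H\cap T$. Consequently the root planes are irreducible, nontrivial and pairwise inequivalent modules of $H\cap T$. This proves all the assertions except irreducibility.

Let a simple ideal $\g_1$ be the orthogonal sum of $H$-invariant subspaces $E$ and $E'$. Each root plane of $\g_1$ lies in one of them. No nonzero $v\in E$ is conjugate to a vector of $E'$. Indeed, if $\Ad(g)v\in E'$, then $\Ad(g)v$ is orthogonal to $\Ad(h)v$ for all $h\in H$, which gives $\delta\ge\pi/2$.

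The long root planes of $\g_1$ are conjugate to each other. So they all lie in the same summand, say $E$. Together with $\ft\cap\g_1$, they span a semisimple subalgebra $\mathfrak k$ of the same rank as $\g_1$. By Kostant's convexity theorem \cite{Ko}, the projection of an adjoint orbit of $\mathfrak k$ to $\ft\cap\g_1$ is the convex hull of a Weyl orbit, and hence contains $0$.

Thus every vector of $\ft\cap\g_1$ is conjugate to a vector in the sum of the long root planes. It follows that every vector of $\g_1$ is conjugate into $E$. So $E'=0$.
\end{proof}

\subsection{Invariance under the Weyl group}

\begin{proposition}\label{weyl}
If $\delta<\pi/4$, then $\Lambda$ is invariant under $W$.
\end{proposition}

\begin{proof}
Let $n\in N(T)$ represent $w\in W$. Choose $h\in H$ with $h=bn$ and $|b|\le\delta$. Let $U\in\Lambda$ satisfy $\|U\|\le2\delta$. Put $t=\exp(wU)\in T$ and
\[
u=h\exp(U)h^{-1}=btb^{-1}\in H .
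\]

Let $V\in\ft$ be a unit vector, and let $V_1=\Ad(b^{-1})V$. The distance from $V_1$ to $\ft$ is at most $\sin\delta$. The map $\Ad(t)-1$ vanishes on $\ft$ and has norm at most $2\sin\delta$. Therefore
\[
|\Ad(u)V-V|=|\Ad(t)V_1-V_1|\le2\sin^2\delta<1 .
\]
So $\Ad(u)$ is small on $\ft$, and $u\in T$ by (\ref{adapted}). By Lemma \ref{log}, $\Ad(h)U=\log u\in\ft$.

These vectors $U$ span $\ft$ by Proposition \ref{dense}. Hence $\Ad(h)$ preserves $\ft$. Since $h\in H$, it also preserves $\Lambda$. Finally, $\Ad(b)$ preserves $\ft$ and is small on it. By Lemma \ref{roots}, $\Ad(h)$ acts on $\ft$ as $w$.
\end{proof}

\section{Finite subgroups of simple groups}

In this section we prove the following proposition.

\begin{proposition}\label{finite}
Let $G$ be simple with trivial center, and let $H$ be a finite subgroup with $\delta=\delta(G,H)<\pi/4$. Then $G=\SO(3)$ and $H$ is icosahedral.
\end{proposition}

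\subsection{Two excluded elements}

The root system argument will leave two configurations. The following lemma removes both.

\begin{lemma}\label{blich}
Let $H\subset G$ be finite with $\delta(G,H)<\pi/4$, and let $0<c<\pi/3$.
\begin{description}
\item{\rm (1)} If $G=\mathrm{PU}(3)$, then $H$ does not contain the class of $\diag(e^{ic},1,e^{-ic})$.
\item{\rm (2)} If $G=\mathrm{Sp}(n)/\{\pm1\}$ with $n\ge2$, then $H$ does not contain the class of $\diag(e^{ic},1,\ldots,1)$.
\end{description}
\end{lemma}

\begin{proof}
Suppose that $H$ contains this element $u$. Let $P$ be $\mathbb C\mathrm P^2$ in (1), and $\mathbb H\mathrm P^{n-1}$ in (2). We use the standard metric, whose diameter and injectivity radius are $\pi/2$. Let $p$ be the second coordinate line in (1), and the first in (2). Then $u$ fixes $p$, and it turns every nonzero vector of $T_pP$ through the angle $c$.

Each $Y\in\g$ is represented by a matrix of operator norm $\|Y\|/2$; in (1) we add a suitable scalar matrix. By Lemma \ref{log}, an element $b$ with $|b|<\pi/4$ therefore moves each point of $P$ by less than $\pi/8$. So every point of $P$ is at distance less than $\pi/8$ from the finite orbit $H\cdot p$. Applying this to a point at distance $\pi/4$ from $p$, we see that the smallest distance $r$ between distinct points of the orbit is less than $\pi/2$.

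By transitivity, there is a point $q=\exp_p\xi$ in the orbit with $|\xi|=r$. Then $uq=\exp_p(u_*\xi)$ is a different point of the orbit. Since $\exp_p$ does not increase distances,
\[
\mathrm{dist}(q,uq)\le|u_*\xi-\xi|=2r\sin(c/2)<r .
\]
This contradicts the choice of $r$.
\end{proof}

\subsection{Proof of Proposition \ref{finite}}

We use induction on $\dim G$, and keep the notation $a$, $m$, $L$, $T$, $\Lambda$ of Section 3.

For every root $\alpha$, the subgroup $\alpha(\Lambda)$ of $\mathbb R$ is discrete, because $H$ is finite. By Proposition \ref{dense},
\begin{equation}\label{calpha}
\alpha(\Lambda)=c_\alpha\mathbb Z,\qquad0<c_\alpha\le2\delta<\pi/2 .
\end{equation}
By Proposition \ref{weyl}, $c_\alpha$ depends only on the length of $\alpha$. Applying $1-s_\alpha$ to a vector $U\in\Lambda$ with $\alpha(U)=c_\alpha$, we also get
\begin{equation}\label{coroot}
c_\alpha\alpha^\vee\in\Lambda .
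\end{equation}

\medskip
\noindent\textbf{The case $\mathrm{rk}\,G=1$.}\quad Here $G=\SO(3)$. By (\ref{calpha}), $H$ contains a rotation of order at least $5$. By Proposition \ref{irred}, $H$ is neither cyclic nor dihedral. Hence $H$ is icosahedral.

\medskip
\noindent\textbf{The case $\mathrm{rk}\,G\ge2$ and $L=T$.}\quad Let $X\in\ft$ be a short logarithm of $a$. It is regular, and we choose the positive roots to be positive on $X$.

We first show that $X$ is a shortest nonzero vector of $\Lambda$ for the Euclidean norm. Let $\theta$ be a long root. By (\ref{calpha}) and (\ref{coroot}), $\Lambda$ contains a nonzero vector of length less than $\pi/|\theta|$. On the other hand, a nonzero vector in the kernel of $\exp$ has some root value in $2\pi\mathbb Z\setminus\{0\}$, so its length is at least $2\pi/|\theta|$. Thus a shortest nonzero vector of $\Lambda$ exponentiates to a nontrivial element of $H$. Its length is therefore at least $m=|X|$, as required.

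For each positive root $\alpha$, the nonzero vector $X-s_\alpha X$ belongs to $\Lambda$. Comparing its length with $|X|$ gives
\begin{equation}\label{cos}
\Big\langle\frac X{|X|},\frac\alpha{|\alpha|}\Big\rangle\ge\frac12 .
\end{equation}
Take two adjacent simple roots $\alpha$ and $\gamma$. Their angle is at least $2\pi/3$. Hence $\alpha/|\alpha|+\gamma/|\gamma|$ has length at most $1$, with equality only when the angle is $2\pi/3$. By (\ref{cos}), equality holds, and this vector is $X/|X|$. Any further simple root would be nonpositive on $X$. So $G=\mathrm{PU}(3)$ and
\[
X=\diag(ic,0,-ic),\qquad c=\alpha(X)=\gamma(X)>0 .
\]

Now $c$ is a positive multiple of $c_\alpha$, and $|X|=c|\alpha^\vee|$. By (\ref{coroot}) and the minimality of $X$, we get $c=c_\alpha$. Let $\omega\in\ft$ satisfy $\alpha(\omega)=1$ and $\gamma(\omega)=0$. Then $|c\omega|<|X|$, so $c\omega\notin\Lambda$. For any $U\in\Lambda$, the vector $c\omega-U$ is therefore nonzero, and all its root values lie in $c\mathbb Z$. Thus $\|c\omega-U\|\ge c$.

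Proposition \ref{dense} now gives $c\le\delta<\pi/4$. This contradicts (1) of Lemma \ref{blich}.

\medskip
\noindent\textbf{The case $\mathrm{rk}\,G\ge2$ and $L\ne T$.}\quad Let $\alpha$ be a root of $L$, and let $S$ be the simple factor of $\bar L$ to which it belongs. By (\ref{descend}), the projection of $\bar H$ to $S$ satisfies the hypothesis of the proposition. By induction, $S=\SO(3)$ and this projection is icosahedral.

The projection contains a rotation through the angle $c_\alpha<\pi/2$. Hence $c_\alpha=2\pi/5$. It follows that
\begin{equation}\label{five}
\gamma(\Lambda)=\tfrac{2\pi}5\mathbb Z\quad\mbox{for every root $\gamma$ with }|\gamma|=|\alpha| .
\end{equation}
In an irreducible root system of rank at least $2$, the roots of a given length contain a system of type $A_2$, except for the short roots of $B_n$ and the long roots of $C_n$, $n\ge2$. So there are three subcases.

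\medskip
\textbf{Subcase 1.}\quad There are roots $\gamma_1,\gamma_2,\gamma_3$ of length $|\alpha|$ with sum zero. Choose $V\in\ft$ with $\gamma_1(V)=\gamma_2(V)=2\pi/15$. For $U\in\Lambda$, the three numbers $\gamma_j(V-U)$ are congruent to $2\pi/15$ modulo $2\pi/5$, by (\ref{five}). Their sum is zero, so one of them is at most $-4\pi/15$. Thus $\|V-U\|\ge4\pi/15>\pi/4$, contrary to Proposition \ref{dense}.

\medskip
\textbf{Subcase 2.}\quad The root $\alpha$ is a short root of $B_n$. There are short roots $\gamma_1,\gamma_2$ such that $\gamma_1\pm\gamma_2$ are roots. Choose $V$ with $\gamma_1(V)=\gamma_2(V)=\pi/5$. For $U\in\Lambda$, (\ref{five}) gives
\[
\|V-U\|\ge|\gamma_1(V-U)|+|\gamma_2(V-U)|\ge2\pi/5 .
\]
This again contradicts Proposition \ref{dense}.

\medskip
\textbf{Subcase 3.}\quad The root $\alpha$ is a long root of $C_n$, so $G=\mathrm{Sp}(n)/\{\pm1\}$. Write the elements of $\ft$ as $\diag(ix_1,\ldots,ix_n)$. The long roots are $\pm2x_j$, and (\ref{five}) says that $\Lambda\subset\frac\pi5\mathbb Z^n$. Distinct points of $\frac\pi5\mathbb Z^n$ are at distance at least $2\pi/5>\delta$ in the norm $\|\cdot\|$. By Proposition \ref{dense}, $\Lambda$ is therefore the whole of $\frac\pi5\mathbb Z^n$. So $H$ contains the class of $\diag(e^{i\pi/5},1,\ldots,1)$, contrary to (2) of Lemma \ref{blich}.

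\medskip
To summarize, the rank of $G$ must be $1$, and $H$ is icosahedral. This proves Proposition \ref{finite}.

\section{Proof of Theorem \ref{main1}}

We first deal with subgroups of positive dimension.

\begin{lemma}\label{average}
Let $G$ be simple with trivial center. If $H$ is a proper closed subgroup of positive dimension, then $\delta(G,H)\ge\pi/4$.
\end{lemma}

\begin{proof}
One of $\mathfrak h$ and $\mathfrak h^\perp$ is a nonzero $H$-invariant subspace $E$ with $\dim E\le\frac12\dim\g$. Let $\Pi$ be the orthogonal projection onto $E$, and let $v\in E$ be a unit vector. By Schur's lemma,
\[
\int_G|\Pi\,\Ad(g)v|^2\,dg=\frac{\dim E}{\dim\g}\le\frac12 .
\]
So, for some $g$, the vector $\Ad(g)v$ makes an angle of at least $\pi/4$ with $E$. Then $d(g,h)\ge\angle(\Ad(g)v,\Ad(h)v)\ge\pi/4$ for all $h\in H$.
\end{proof}

Now write $G=G_1\times\cdots\times G_s$ with simple factors. We have $|g|=\max_j|g_j|$. For a product subgroup, $\delta$ is thus the maximum of its values on the factors. Hence (3) implies (2), and (2) implies (1). It remains to prove that (1) implies (3), since this also gives the inequality $\delta(G,H)\ge\beta$.

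Assume that $\delta(G,H)<\pi/4$, and let $H_j$ be the projection of $H$ to $G_j$. Then $\delta(G_j,H_j)<\pi/4$. By Lemma \ref{average} and Proposition \ref{finite}, either $H_j=G_j$, or $G_j=\SO(3)$ and $H_j$ is icosahedral. In both cases $H_j$ is perfect and has no proper nontrivial closed normal subgroup.

We claim that $H$ projects onto $H_i\times H_j$ whenever $i\ne j$. Otherwise, by Goursat's lemma, the projection is the graph of a continuous isomorphism $\varphi:H_i\to H_j$. Choose $g\in G_i$ with $|g|=\pi$. Approximating $(g,e)$ by an element of the graph, we find $h\in H_i$ with
\[
d(g,h)<\pi/4\qquad\mbox{and}\qquad|\varphi(h)|<\pi/4 .
\]
If the two groups are connected, then $|h|=|\varphi(h)|$. If they are icosahedral, then $\varphi(h)=e$, so $h=e$. In either case $|h|<\pi/4$, and hence $|g|<\pi/2$. This contradiction proves the claim.

Fix $i$. For $j\ne i$, let $N_j$ be the kernel of $H\to H_j$. It is normal in $H$, and by the claim it projects onto $H_i$. The iterated commutator subgroup of these $N_j$ lies in their intersection. It still projects onto $H_i$, because $H_i$ is perfect. Hence $H_i\subset H$, and $H=H_1\times\cdots\times H_s$. Since $H\neq G$, at least one factor is icosahedral. This proves Theorem \ref{main1}.

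\begin{remark}\rm
Suppose that every element of $G$ lies within distance $r$ of a subset $A$. Applying Theorem \ref{main1} to the closed subgroup generated by $A$, we see that $A$ generates a dense subgroup if $r<\beta$. The icosahedral group shows that this threshold is sharp. For $G=\mathrm{PU}(n)$ with $n\ge3$, the condition $r<\pi/4$ suffices. We do not claim that $\pi/4$ is optimal there.
\end{remark}

\section{Proofs of Theorems \ref{main2} and \ref{main3}}

The groups in this section may have a center. We write $\bar G=G/Z(G)$, and we now denote by $\bar H$ the image of $H$ in $\bar G$. An element of $G$ has the same rotation angles as its image in $\bar G$.

\subsection{The Chebyshev norm}

Let $M$ be a compact connected homogeneous Riemannian manifold with $\sec\le1$ and diameter $D<\pi/2$. Let $G$ be the identity component of its isometry group, and let $H$ be the isotropy group at a point $o$. We view $\g$ as the space of Killing fields, and put
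\[
N(X)=\max_{x\in M}|X(x)| .
\]
This is an $\Ad(G)$-invariant norm, so it subduces a normal homogeneous Finsler metric on $M$, possibly not smooth. The next lemma says that this metric is close to the given one. The lemma after it compares $N$ with the operator norm.

\begin{lemma}\label{cheb}
For all $X\in\g$ and $y\in M$, we have $|X(y)|\ge N(X)\cos D$. In particular, a nonzero Killing field has no zeros, and $H$ is finite.
\end{lemma}

\begin{proof}
Let $X\ne0$, and let $x$ be a maximum point of its length. Along a minimal unit speed geodesic $\sigma$ from $x$ to $y$, the field $X$ is a Jacobi field. Put $f(t)=|X(\sigma(t))|$. Then $f(0)=N(X)$ and $f'(0)=0$. As long as $f>0$,
\[
ff''=|X'|^2-(f')^2-\langle R(X,\dot\sigma)\dot\sigma,X\rangle\ge-f^2 .
\]
Hence $f'\cos t+f\sin t$ is nondecreasing and nonnegative. So $f/\cos t$ is nondecreasing. It follows that $f$ stays positive and $f(t)\ge N(X)\cos t$, which proves the inequality. The Lie algebra of $H$ is therefore zero, and $H$ is finite because it is compact.
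\end{proof}

\begin{lemma}\label{opnorm}
For all $X\in\g$, we have $\|X\|\le2N(X)$.
\end{lemma}

\begin{proof}
Let $X\ne0$, let $x$ be a maximum point of its length, and put $N=N(X)$. The operator $A=(\nabla X)_x$ is skew-symmetric. The orbit of $X$ through $x$ is a geodesic, since $x$ is a critical point of $|X|^2$. At $x$ we have
\[
0\ge\tfrac12\mathrm{Hess}\,|X|^2(v,v)=|Av|^2-\langle R(v,X)X,v\rangle .
\]
As $\sec\le1$, it follows that $|Av|\le N|v|$.

Put $\lambda=\|X\|$, and choose a nonzero complex Killing field $Y$ with $[X,Y]=i\lambda Y$. By Lemma \ref{cheb}, the vector $v=Y(x)$ is nonzero. We have $\nabla_XY=(\nabla X+i\lambda)Y$. The Killing equation also gives $\nabla_X(\nabla X)=R(X,X)=0$. So the Jacobi equation for $Y$ along the orbit, evaluated at $x$, is
\[
(A+i\lambda)^2v+R(v,X)X=0 .
\]
The operator $A+i\lambda$ is skew-Hermitian. Taking the Hermitian product with $v$, we obtain
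\[
|(A+i\lambda)v|^2=\langle R(v,X)X,v\rangle\le N^2|v|^2 .
\]
Therefore $\lambda|v|\le|Av|+N|v|\le2N|v|$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

Assume that $D<\pi/8$. By Lemma \ref{cheb}, the map $G\to M$ is a finite covering. The metric pulls back to the left invariant metric given by the $\Ad(H)$-invariant Euclidean norm $X\mapsto|X(o)|$. If $G$ is abelian, then $M$ is a flat torus. So we assume that $\bar G$ is nontrivial.

Let $g\in G$. A minimal geodesic from $o$ to $g\cdot o$ lifts to a curve of length at most $D$ from $e$ to a point of $gH$. Lemmas \ref{cheb} and \ref{opnorm} give $\|X\|\le2|X(o)|/\cos D$. By (\ref{length}),
\begin{equation}\label{first}
\delta(\bar G,\bar H)\le\frac{2D}{\cos D}<\frac\pi3 .
\end{equation}

We can now apply Proposition \ref{irred}. The simple ideals of $\g$ are irreducible, nontrivial and pairwise inequivalent $H$-modules, while $H$ acts trivially on the center of $\g$. By Schur's lemma, every $\Ad(H)$-invariant inner product on $\g$ is $\Ad(G)$-invariant. So the metric on $G$ is bi-invariant, and $N(X)=|X(o)|$ for all $X$.

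Repeating the argument for (\ref{first}) with this equality, we obtain
\[
\delta(\bar G,\bar H)\le2D<\pi/4 .
\]
Since $\bar H$ is finite, Theorem \ref{main1} gives $\bar G=\SO(3)^k$ and $\bar H=I^k$, with $k\geq 1$.

Pass to a finite cover $(S^3)^k\times T^l$ of $G$, and let $\tilde H$ be the preimage of $H$. Consider the elements of $\tilde H$ whose images lie in the $j$-th factor of $I^k$. Their commutators generate a subgroup of the $j$-th factor $S^3$ which maps onto $I$. This subgroup contains $-1$, the square of a lift of an involution, so it is $I^*$. Hence
\[
(I^*)^k\subset\tilde H\subset(I^*)^k\times T^l .
\]
Thus $\tilde H=(I^*)^k\times C$ for a finite subgroup $C\subset T^l$.

A bi-invariant metric on $(S^3)^k\times T^l$ is a product of round metrics and a flat one. Consequently $M$ is the Riemannian product of $k$ Poincar\'e spheres, of radii $r_j\ge1$, and the flat torus $T^l/C$. Its diameter satisfies
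\[
D^2=(r_1^2+\cdots+r_k^2)\,\beta^2/4+\mathrm{diam}(T^l/C)^2 .
\]
Since $\sqrt2\,\beta/2>\pi/8$, we have $k=1$. Moreover $D\ge\beta/2$, with equality exactly when $r_1=1$ and $l=0$. As $\beta/2<\pi/8$, this proves all the assertions of Theorem \ref{main2}.

\subsection{Proof of Theorem \ref{main3}}

Let $F$ be subduced from the bi-invariant metric $\bar F$. We claim that every horizontal lift $X$ with $\bar F(X)=1$ satisfies $\|X\|\le2$.

Otherwise, choose $l$ with $2\pi/\|X\|<l<\pi$. The exponential map of $(G,\bar F)$ at $e$ is the exponential map of the group. So the geodesic $\exp(tX)$ has a conjugate point at $t=2\pi/\|X\|$. By Jacobi's theorem, its segment over $[0,l]$ can be shortened by arbitrarily small variations with fixed end points. Projecting to $G/H$, we see that the same is true of the unit speed geodesic $\exp(tX)\cdot o$, $0\le t\le l$.

However, the flag curvature is at most $1$ and $l<\pi$. By the Rauch comparison theorem, this geodesic has no conjugate points, so it minimizes length among nearby curves with the same end points. (See \cite{BCS} for these facts in Finsler geometry.) This contradiction proves the claim.

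Let $D$ be the diameter of $(G/H,F)$. Every point of $G/H$ has the form $\exp(tX)\cdot o$, with $X$ as above and $0\le t\le D$. By the claim and (\ref{length}), $\delta(\bar G,\bar H)\le2D$. If $\bar H\ne\bar G$, then Theorem \ref{main1} gives $D\ge\beta/2$. If $\bar H=\bar G$, then the center of $G$ acts transitively, and $G/H$ is a torus with a translation invariant metric. This completes the proof of Theorem \ref{main3}.

\begin{remark}\rm
In Theorem \ref{main2}, homogeneity cannot be weakened to local homogeneity, since a compact hyperbolic manifold can be rescaled to have arbitrarily small diameter. In Theorem \ref{main3}, we do not know whether normality can be dropped. The proof of Lemma \ref{cheb} does not carry over, because the Finsler Jacobi equation measures a Killing field in an inner product which depends on the direction of the geodesic.
\end{remark}

\end{document}
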